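\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title[Singularities of Monge--Amp\`ere metrics]{Singularities of Monge--Amp\`ere metrics on boundaries of polytopes and the mean width flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotics of a Monge--Amp\`ere metric near a singular point modelled on an arbitrary pair of polytopes, in any dimension, without symmetry, and uniformly up to the discriminant. The metric follows the gradient flow of the product of the mean widths of the two polytopes. For the tropical Monge--Amp\`ere equation on the boundary of a simplex of any dimension we also compute the next term, and obtain at every singular point an explicit model with relative error $O(1/|\log|z||)$. The two-dimensional case is the theorem of Jonsson, McCleerey, Patram and Scott.
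\end{abstract}

\maketitle

\section{Introduction}

In connection with the SYZ conjecture, Gross--Wilson \cite{GW} and Kontsevich--Soibelman \cite{KS} predicted that maximally degenerating Calabi--Yau manifolds collapse to affine manifolds with a Monge--Amp\`ere metric that is singular in codimension two. On surfaces, the metrics of \cite{GW} and of Loftin \cite{Lof} have a conformal factor that grows logarithmically at each singular point.

Following Li's work on the Fermat family \cite{Li22}, Hultgren, Jonsson, Mazzon and McCleerey \cite{HJMM} solved a tropical Monge--Amp\`ere equation on the boundary $B$ of a $(d+1)$-simplex. The solution $\psi$ defines a smooth Monge--Amp\`ere metric $g$ outside a set of codimension two \cite{AH,AHJMM}. For $d=2$, Jonsson, McCleerey, Patram and Scott \cite[Theorem 1.1]{JMPS} found a coordinate $z$ at each singular point in which
\begin{equation}\label{jmps}
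g=(-\log|z|+O(1))\,|dz|^2.
\end{equation}
Their proof uses the symmetries of the simplex and the harmonicity of the conformal factor.

For $d\ge3$ the singular set is stratified and there is no such reduction to a linear equation. Zharkov \cite{Zha} proposed describing the singularities by a pair of simplices, in coordinates given by a partial Legendre transform. For the trivalent vertices in dimension three, Loftin, Yau and Zaslow \cite{LYZ} studied a conical ansatz, and Li \cite[\S3.10]{Li19} predicted that the coefficients of the metric drift with the scale according to a renormalization flow. On the side of optimal transport, Collins and Tong \cite{CT} proved $C^{1,1-\epsilon}$ estimates on convex domains, and Collins, Firester and Tong \cite{CFT} gave criteria for $C^{1,1}$ regularity. In this paper we find the asymptotics of the metric itself.

Write $x=(s,w,\sigma)\in\R^a\times\R^{d-a-b}\times\R^b$ with $a,b\ge1$, and let $t\in\R^b$ be the last component of a second point $y$. Let $P\subset\R^a$ and $Q\subset\R^b$ be polytopes with $0$ in their interiors and support functions $h_P,h_Q$. We consider transports of Lebesgue measure that maximize
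\begin{equation}\label{cost}
c(x,y)=x\cdot y+h_P(s)h_Q(t),
\end{equation}
with potentials $u(x)$ and $v(y)$. This is the local form of transport between the boundaries of two polytopes at points whose facet normals all pair to $1$; see Section \ref{setup}. On the graph of the transport map we use Zharkov's coordinates
\[
z=(s,w,t),\qquad\text{and we put } L=-\log|z|.
\]
The discriminant $\Sigma$ is the set where neither $h_P(s)$ nor $h_Q(t)$ is differentiable. The metric $g$ is $D^2u$ where $h_P$ is differentiable and $D^2v$ where $h_Q$ is. Two segments give a focus-focus singularity, and a triangle and a segment give a trivalent vertex.

For a positive definite form $V$ on $\R^a$, let $\E_V$ be the mean for the probability measure proportional to $e^{-V(s)/2}ds$. Up to a dimensional factor, $\E_Vh_P$ is the mean width of $P$ in the dual metric. Call $V$ \emph{minimal} if it minimizes $\E_Vh_P$ among forms of the same determinant. A minimal form is unique up to scale \cite{GM}. The \emph{mean width flow} is
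\begin{equation}\label{flow}
\frac{dV}{d\ell}=\E_W[h_Q]\;\E_V[D^2h_P],\qquad
\frac{dW}{d\ell}=\E_V[h_P]\;\E_W[D^2h_Q].
\end{equation}
If $V_0,W_0$ are minimal and $\E_{V_0}h_P\cdot\E_{W_0}h_Q=1$, it has the solution
\begin{equation}\label{selfsim}
V=(\kappa\ell)^{\frac{2b}{a+b}}V_0,\qquad W=(\kappa\ell)^{\frac{2a}{a+b}}W_0,\qquad \kappa:=\tfrac12\big(\tfrac1a+\tfrac1b\big).
\end{equation}
Given a small $z\notin\Sigma$, start along this solution. Delete each vertex $p$ of $P$ at time $-\log(h_P(s)-p\cdot s)$ and each vertex $q$ of $Q$ at time $-\log(h_Q(t)-q\cdot t)$, continuing \eqref{flow} with the hulls of the remaining vertices. The flow stops when one hull is a point. Let $V_z,W_z$ be the final values.

\begin{thm}\label{A}
Suppose that $u$ and $v$ are potentials for a transport between neighborhoods of $0$, and that they vanish at $0$ and only there. Then the transport map is a homeomorphism near $0$, and $z$ is a continuous coordinate, smooth off $\Sigma$. There are $V_0,W_0$ as in \eqref{selfsim} and a positive definite form $E$ such that
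\[
g=(1+o(1))\big(V_z(ds)+E(dw)+W_z(dt)\big)
\]
as $z\to0$, uniformly on the complement of $\Sigma$. In particular, if $\dist(z,\Sigma)\ge|z|^{1+o(1)}$, then
\[
g=(1+o(1))\Big((\kappa L)^{\frac{2b}{a+b}}V_0(ds)+E(dw)+(\kappa L)^{\frac{2a}{a+b}}W_0(dt)\Big).
\]
Such potentials exist for every pair $P,Q$.
\end{thm}

These estimates are two-sided inequalities between quadratic forms. They say that the metric puts both polytopes in minimal mean width position. For instance, a trivalent vertex acquires an $S_3$ symmetry in the limit even when the solution has none.

Theorem \ref{A} applies at every singular point of $B$, with $P$ and $Q$ simplices. There we may write $s=(s_0,\dots,s_a)$ and $t=(t_0,\dots,t_b)$, each with sum zero, so that $h_P=\max s_i$ and $h_Q=\max t_j$. To reach the accuracy of \eqref{jmps} we need a term of order $\log L$. Let $\gamma_{a,i}$ be the $L^2$ norm of the degree $i$ Hermite component of the maximum of $a+1$ independent standard Gaussians. Thus $\gamma_a:=\gamma_{a,0}$ is the expected maximum. Put
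\begin{equation}\label{nu}
\nu=\frac12+\frac1{\kappa\gamma_a^2\gamma_b^2}\sum_{i+j\ge3}\frac{(i-1)(j-1)}{i+j-2}\,\gamma_{a,i}^2\gamma_{b,j}^2 .
\end{equation}
The series converges absolutely, since $\sum_i i\gamma_{a,i}^2<\infty$ for a Lipschitz function.

\begin{thm}\label{B}
Let $g$ be the metric of \cite{HJMM} on the boundary of the $(d+1)$-simplex, $d\ge2$. Near any singular point,
\[
g=(1+O(1/L))\big(V_{z'}(ds)+E(dw)+W_{z'}(dt)\big),\qquad
z'=\big(L^{\frac b{a+b}-\nu}s,\;w,\;L^{\frac a{a+b}-\nu}t\big),
\]
uniformly on the regular locus. The forms $V_{z'},W_{z'}$ are given explicitly by \eqref{explicit}. In particular, there is $C_0>0$ such that, where the largest entries of $s$ and of $t$ exceed the others by a fixed multiple of $|z|$,
\begin{gather*}
g=(1+O(1/L))\Big(C_0\Lambda^{\frac{2b}{a+b}}|ds|^2+E(dw)+C_0^{-1}\Lambda^{\frac{2a}{a+b}}|dt|^2\Big),\\
\Lambda=\kappa\gamma_a\gamma_b\Big(L+\big(\nu-\tfrac{\max(a,b)}{a+b}\big)\log L\Big).
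\end{gather*}
\end{thm}

Standard Gaussians with correlation $\rho$ satisfy $\E|XX'|=\frac2\pi(\sqrt{1-\rho^2}+\rho\arcsin\rho)$, so $\sum_i(1-i)\gamma_{1,i}^2\rho^i=\frac1\pi\sqrt{1-\rho^2}$. The square of this series has no terms of degree at least three. Hence $\nu=\frac12$ when $a=b=1$, and Theorem \ref{B} for $d=2$ is \eqref{jmps}. Without symmetry we prove only the error $o(1)$.

The main difficulty is that the metric changes by an unbounded amount as the scale shrinks, so that errors made at different scales could be amplified. This does not happen, because \eqref{flow} is the gradient flow of a convex function on $SL_d/SO_d$ and so does not increase distances.

In Section \ref{setup} we set up the local transport problem. In Section \ref{blowup} we show that its blow-ups are quadratic. In Section \ref{secflow} we study the flow and compare it with a single change of scale. Theorems \ref{A} and \ref{B} are proved in Sections \ref{secA} and \ref{secB}.

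\section{The Tropical Monge--Amp\`ere Equation near a Singular Point}\label{setup}

\subsection{The Local Problem}
We regard $P,Q$ as polytopes spanning orthogonal subspaces of $\R^d$, so that $z=(x\bmod\spn Q,\ y\bmod Q^\perp)$. It is useful to allow costs
\[
c(x,y)=x\cdot y+f(x)k(y),
\]
where $f,k\ge0$ are convex and piecewise affine, vanish at $0$, and have slopes in $\spn P$ and $\spn Q$ respectively. A \emph{solution} consists of bounded open sets $U,U^*$, functions on $\R^d$ with
\[
u(x)=\max_{y\in\overline{U^*}}\big(c(x,y)-v(y)\big),\qquad v(y)=\max_{x\in\overline U}\big(c(x,y)-u(x)\big),
\]
and a measure preserving bijection $T$, between subsets of full measure of $U$ and $U^*$, whose graph lies in
\[
\Gamma=\{(x,y)\in\overline U\times\overline{U^*}:u(x)+v(y)=c(x,y)\}.
\]
It is \emph{centered} if $c$ is \eqref{cost}, $0\in U\cap U^*$, $u(0)=v(0)=0$, and $u,v>0$ elsewhere. This is the hypothesis of Theorem \ref{A}.

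\begin{lem}\label{basic}
The following hold, as do the statements with $u$ and $v$ exchanged.
\begin{enumerate}
\item $u$ is convex, and $y+k(y)\partial f(x)\subset\partial u(x)$ for $(x,y)\in\Gamma$. Hence $T=\nabla u-k(\nabla u)\nabla f$ almost everywhere.
\item $\Delta u\ge d$ on $U$.
\item If $(x,y),(x',y')\in\Gamma$ have the same $z$, then $(x,y')\in\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
The cost is convex in $x$, and $k$ is invariant under translations in $\spn P$. This gives (1). Where $\nabla f=p$, the map $\nabla u$ is $T$ followed by the volume preserving shear $y\mapsto y+k(y)p$. So $\det D^2u\ge1$ almost everywhere, which gives (2). In (3) we have $c(x,y)+c(x',y')=c(x,y')+c(x',y)$.
\end{proof}

Three operations take solutions to solutions.

(a) Given $G=\cL^T\cL$ with $\det\cL=1$, we \emph{normalize by $G$ at scale $r$} by using the coordinates $\cL x/r$ and $\cL^{-T}y/r$, dividing $u,v$ by $r^2$ and $f,k$ by $r$. The polytopes become $\cL^{-T}P$ and $\cL Q$.

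(b) If $f(x_0)=k(y_0)=0$, we \emph{move the origin} to $(x_0,y_0)$ by translating $f,k$ and using the potentials
\[
u(x_0+x)-y_0\cdot x-c_0,\qquad v(y_0+y)-x_0\cdot(y_0+y)+c_0,
\]
with $c_0\in\R$. If $(x_0,y_0)\in\spn Q\times Q^\perp$, this changes neither $c$ nor $z$.

(c) For the cost \eqref{cost} and $p\in P$, $q\in Q$, the shears
\begin{equation}\label{gauge}
\tilde x=x+h_{P-p}(x)q,\qquad\tilde y=y+h_Q(y)p
\end{equation}
preserve volume and $z$, and $c(x,y)=\tilde x\cdot\tilde y+h_{P-p}(\tilde x)h_{Q-q}(\tilde y)$.

We use two classical facts about Alexandrov solutions of $\det D^2u=1$: strictly convex ones are smooth, and entire ones are quadratic \cite{Fig}.

Suppose that $\Gamma$ is the graph of a homeomorphism near a point with $z\notin\Sigma$, and take $p\in\partial h_P(x)$, $q\in\partial h_Q(y)$ at that point. Nearby the cost is $\tilde x\cdot\tilde y$. As a function of $\tilde x$, the potential $u$ is then a strictly convex solution of $\det D^2u=1$, so it is smooth. Its Hessian $G$ is the metric $g$. Indeed, $\tilde x=x$ if $h_P$ is locally linear, while $\tilde y$ is linear in $y$ if $h_Q$ is, and the Legendre transform is an isometry. Completing the square in $d\tilde\sigma$ shows that $z$ is a smooth coordinate and that
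\begin{equation}\label{mixed}
g=G_{\rm quot}(ds,dw)+(G|_{\spn Q})^{-1}(dt),
\end{equation}
where $G_{\rm quot}$ is the quotient form on $\R^d/\spn Q$. A two-sided multiplicative estimate for $G$ gives the same estimate for \eqref{mixed}.

\subsection{Reduction to the Local Problem}\label{reduction}
Let $A,B$ be the boundaries of lattice polytopes in dual spaces. Let $m_i$, $i\in I$, be the primitive outer normals of the facets through $o\in B$, and $n_j$, $j\in J$, those through $o'\in A$. Suppose that $\langle m_i,n_j\rangle=1$ for all $i\in I$, $j\in J$. With $\bar m,\bar n$ the averages, put
\[
P=\mathrm{Hull}\{m_i-\bar m\},\qquad Q=\mathrm{Hull}\{n_j-\bar n\}.
\]
Then $B$ and $A$ are locally parametrized by
\[
o+x-h_P(x)\bar n\quad(x\in\bar m^\perp),\qquad o'+y-h_Q(y)\bar m\quad(y\in\bar n^\perp).
\]
The pairing of these points is \eqref{cost}, up to functions of $x$ or $y$ alone. Since $\langle m_i,\bar n\rangle=1$, the lattice measures of all facets through $o$ become the same Lebesgue measure in $x$, and similarly in $y$. A constant ratio between the two measures is removed by scaling a pair of dual bases.

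For the simplex, $A$ and $B$ have vertices $m_0,\dots,m_{d+1}$ and $n_0,\dots,n_{d+1}$ with $\langle m_i,n_j\rangle=1-(d+2)\delta_{ij}$. The solution $\psi$ and its transform $\psi^c(m)=\max_B(\langle m,\cdot\rangle-\psi)$ are invariant under permutations. We use the following facts from \cite[\S\S1--3, in particular Theorem B and its proof]{AHJMM}.
\begin{itemize}
\item The set $\{\psi(n)+\psi^c(m)=\langle m,n\rangle\}$ is the graph of a homeomorphism $\partial^c\psi\colon B\to A$ preserving normalized Lebesgue measure.
\item The point $\partial^c\psi(n)$ lies on the facet with normal $n_j$ exactly when the $j$th barycentric coordinate of $n$ is maximal.
\item A point is singular exactly when it and its image each lie on at least two facets. Elsewhere $g$ is the Hessian of $\psi$, or the pullback of the Hessian of $\psi^c$, on an open facet.
\end{itemize}
For $o$ singular and $o'=\partial^c\psi(o)$, the sets $I,J$ are therefore disjoint. We obtain a centered solution with $a=|I|-1$, $b=|J|-1$ and
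\[
s_i=\langle m_i-\bar m,n\rangle,\qquad t_j=\langle\partial^c\psi(n),n_j-\bar n\rangle.
\]
We take $U$ invariant under the permutations of $I$ and of $J$, and let $w$ be a basis of the invariant linear functions of $x$.

\section{Blow-ups of the Convex Potential}\label{blowup}

Fix a centered solution. For small $r$, the sections $S_r=\{u\le r^2\}\subset U$ and $S_r^*=\{v\le r^2\}\subset U^*$ are compact convex neighborhoods of $0$. Normalize at scale $r$ by the form that makes the John ellipsoid of $S_r$ round, and call the result $u_r,v_r,P_r,Q_r$. We write $\B_\rho$ for the ball of radius $\rho$ about $0$.

\begin{prop}\label{flat}
As $r\to0$, the functions $u_r,v_r$ converge locally uniformly to $|x|^2/2$, and $\diam P_r\diam Q_r\to0$.
\end{prop}

We first adapt the monotonicity formula of Collins--Tong \cite{CT} to our cost, with a proof that needs no regularity. For a unit vector $\xi$ let
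\[
R(\xi,r)=\sup\{\rho:\rho\,\partial_\rho u(\rho\xi)\le r^2\}.
\]
By convexity, $R(\cdot,r)$ lies between the radial functions of $\frac12S_r$ and $S_r$, and $\log R$ is Lipschitz in $\log r$ with derivative $\vk\in[0,2]$. Define $R_*,\vk_*$ from $v$ in the same way. For almost every $x$ and $y=Tx$, Lemma \ref{basic} gives
\begin{equation}\label{euler}
x\cdot\nabla u(x)=u(x)+v(y)=y\cdot\nabla v(y).
\end{equation}
Hence we may define $\Theta$ by $r^d\Theta(r)=\frac1d\int R^dd\xi=\frac1d\int R_*^dd\xi$.

\begin{lem}\label{mono}
For almost every small $r$,
\[
-2r^{d+1}\Theta'(r)\ge\int\big(R^d(\vk-1)^2+R_*^d(\vk_*-1)^2\big)\,d\xi .
\]
Moreover $\Theta$ has a finite limit at $0$, and $|S_r|\asymp|S_r^*|\asymp r^d$.
\end{lem}
\begin{proof}
For almost every $x$, the function $u$ is twice differentiable at $x$, and $v$ is at $y=Tx$. Put $\alpha=D^2u(x,x)/c(x,y)$ and $\alpha_*=D^2v(y,y)/c(x,y)$. The function
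\[
(\lambda,\mu)\mapsto u(\lambda x)+v(\mu y)-\lambda\mu\,c(x,y)
\]
has a local minimum at $(1,1)$. So $\alpha\alpha_*\ge1$, that is, $\frac2{1+\alpha}+\frac2{1+\alpha_*}\le2$.

On $Z=\{r_1^2<x\cdot\nabla u\le r_2^2\}$ substitute $x=R(\xi,r)\xi$. Then $dx=R^d\vk\,d\xi\,dr/r$, and $\vk=2/(1+\alpha)$ almost everywhere for this measure. Doing the same on $T(Z)$ gives
\[
\iint(R^d\vk+R_*^d\vk_*)\,d\xi\frac{dr}r=2|Z|,\qquad\iint(R^d\vk^2+R_*^d\vk_*^2)\,d\xi\frac{dr}r\le2|Z|.
\]
Expanding the squares and letting $r_2\to r_1$ proves the inequality.

Thus $\Theta$ is nonincreasing, so $|S_r|,|S_r^*|\ge r^d\Theta(r)\ge r^d/C$. In unimodular coordinates where the John ellipsoid of $S_r$ is a ball of radius $\rho$, the inequalities $\Delta u\ge d$ and $0\le u\le r^2$ give $\rho^2\le2r^2$. So $|S_r|\le Cr^d$, and likewise for $S^*_r$. In particular $\Theta$ is bounded.
\end{proof}

\begin{lem}\label{round}
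The sets $S=\{u_r\le1\}$ and $S^*=\{v_r\le1\}$ lie between $\B_{1/C}$ and $\B_C$, and $\diam P_r\diam Q_r\le C$.
\end{lem}
\begin{proof}
We drop the subscript $r$. We have $c\le2$ on $S\times S^*$. Conversely,
\begin{equation}\label{polar}
c(x,\cdot)\le1\text{ on }S^*\ \Longrightarrow\ x\in S,
\end{equation}
and symmetrically. This is because $c$ is homogeneous in $y$, and $v(\lambda y)\ge\lambda$ for $y\in\partial S^*$ and $\lambda\ge1$.

By Lemma \ref{mono} and John's theorem, $S\subset\B_C$ and $S$ contains some ball of radius $1/C$. So there are a vertex $p$ and a set $Z\subset S$ with $|Z|\ge1/C$ on which $\nabla h_P=p$ and $|\nabla u|\le C$. By \eqref{euler}, $v\circ T\le C$ on $Z$.

Let $\Psi(y)=y+h_Q(y)p$. By \eqref{gauge} with $q=0$, the function $v\circ\Psi^{-1}$ is convex. So $\Psi(S^*)$ is a convex set of bounded volume. It contains $C^{-1}\nabla u(Z)$, a bounded set whose measure is bounded below. Hence $\Psi(S^*)\subset\B_C$.

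Let $\alpha=\max_Sh_{P-p}$ and $\beta=\max_{S^*}h_Q$. From $c(x,y)=x\cdot\Psi(y)+h_{P-p}(x)h_Q(y)$ we get $\alpha\beta\le C$. Since $P\perp Q$, \eqref{polar} gives $Q\subset\beta S$ and $P-p\subset\alpha S^*$. As $\Psi$ is the identity on $\spn P$, it follows that $\diam P\diam Q\le C$. Therefore $S^*\subset\B_C$ and $c(x,y)\le C|x||y|$. Now \eqref{polar} gives the inner balls.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Take a sequence $r\to0$; we pass to subsequences freely. Apply Lemma \ref{mono} to the normalized solutions. Their functions $\Theta$ tend to a constant, and by Lemma \ref{round} their functions $R$ are locally bounded above and below. So $\vk\to1$ in $L^2_{\rm loc}$ along almost every ray. On such a ray,
\[
u_r(\rho\xi)=\frac{\rho^2}{2R(\xi,1)^2}+o(1)
\]
locally uniformly in $\rho$. By convexity, $u_r$ converges locally uniformly to a $2$-homogeneous function $u\asymp|x|^2$. Likewise $v_r\to v$, and the normalized domains exhaust $\R^d$.

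Scaling $P_r$ and $Q_r$ by reciprocal factors does not change the cost. So we may assume that they have equal diameters and converge to polytopes $P,Q$. By Lemma \ref{basic}(1), the transport maps converge almost everywhere, and they and their inverses are locally uniformly bounded. The limit $T$ therefore preserves Lebesgue measure, and $u+v\ge c$ with equality on its graph. Thus Lemma \ref{basic}(1) and \eqref{euler} hold in the limit. Homogeneity then gives $u=v\circ T$.

Let $\Pi$ be the orthogonal projection onto $\spn P$. For $y=Tx$,
\[
\Pi x\cdot\nabla u(x)-\Pi y\cdot\nabla v(y)=h_P(x)h_Q(y).
\]
Multiply by $e^{-u(x)}=e^{-v(y)}$ and integrate. Both terms on the left give $\tr\Pi\int e^{-u}$, so $h_P(x)h_Q(Tx)=0$ almost everywhere. (Compare the moment map obstruction in \cite{CFT}.) The inclusions $-P\subset CP$ and $-Q\subset CQ$ survive linear maps and limits. So $h_P$ and $h_Q$ are positive almost everywhere unless $P=Q=\{0\}$, and the latter must hold.

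Now $\nabla u$ preserves Lebesgue measure, so $u$ is an entire Alexandrov solution of $\det D^2u=1$ and is quadratic. The John ellipsoid of $\{u\le1\}$ is round. Hence $u=|x|^2/2$, $T$ is the identity, and $v=u$.
\end{proof}

\section{The Mean Width Flow and the Change of Scale}\label{secflow}

\subsection{The Flow}
Let $\E$ be the standard Gaussian mean, applied also to distributions. If $\Omega$ is homogeneous of degree $j$, then
\begin{equation}\label{gauss}
\E\Delta\Omega=\E[x\cdot\nabla\Omega]=j\,\E\Omega.
\end{equation}
For a polytope $K$, the matrix $M_K=\E D^2h_K\ge0$ thus has trace $\E h_K\asymp\diam K$.

Give the space of positive definite forms of determinant one the metric $\tr(G^{-1}dG)^2$, which makes it a Hadamard manifold. For polytopes $P,Q$ in orthogonal subspaces, define
\[
F(\cL^T\cL)=F_{P,Q}(\cL^T\cL)=\E h_{\cL^{-T}P}\cdot\E h_{\cL Q}.
\]
This function is unchanged by translating the polytopes, and is monotone under inclusion.

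\begin{lem}\label{convex}
The function $F$ is smooth and geodesically convex, $|\nabla^2F|\le CF$, and
\[
-2\nabla F(\Id)=(\tr M_Q)M_P-(\tr M_P)M_Q .
\]
Hence $|\nabla F|\le F$. The flow $\Phi_\ell$ of $-2\nabla F$ does not increase distances, and $dF/d\ell\le-F^2/d$ along it.
\end{lem}
\begin{proof}
By linear invariance it suffices to work at $\Id$. We may assume that $P$ and $Q$ contain $0$. Differentiating the Gaussian density gives smoothness and the bound on $\nabla^2F$. As in \cite{GM}, the inequality $h_K(\cL^Tx)\ge\nabla h_K(x)\cdot\cL^Tx$ gives
\begin{equation}\label{GMineq}
\E h_{\cL K}\ge\tr(\cL M_K),
\end{equation}
with equality at $\cL=\Id$. So for symmetric trace-free $X$,
\[
F(e^{\rho X})\ge\tr(e^{-\rho X/2}M_P)\,\tr(e^{\rho X/2}M_Q),
\]
with equality at $\rho=0$. The right side is a nonnegative combination of exponentials in $\rho$. This gives convexity and the formula for the gradient. Since $M_PM_Q=0$, we get $F^2/2d\le|\nabla F|^2\le F^2/2$. The statement on distances follows from convexity and the first variation of length.
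\end{proof}

On block diagonal forms $V\oplus E\oplus W^{-1}$, the flow fixes $E$ and is \eqref{flow}. Call a flow line $G^0(\ell)$ \emph{self-similar} if it is block diagonal with $V,W$ as in \eqref{selfsim}.

\begin{lem}\label{limit}
Let $P,Q$ be as in the introduction and let $\vt>0$. If $\dist(G_{n+1},\Phi_\vt G_n)=O(n^{-2})$, then $\dist(G_n,G^0(n\vt))\to0$ for some self-similar $G^0$.
\end{lem}
\begin{proof}
First consider a block diagonal flow line, and put $\varsigma=\int F\,d\ell$. Then $\varsigma\to\infty$, since $1/F$ grows at most linearly. In the time $\varsigma$, the form $e^{-\varsigma/a}V$ follows the downward gradient flow of $2\log\E_Vh_P$ on forms of fixed determinant. This function is proper. At a critical point $M_P$ is scalar on $\R^a$ in orthonormal coordinates, so by \eqref{GMineq} that point is the unique minimum. Thus $e^{-\varsigma/a}V$ and $e^{-\varsigma/b}W$ converge to minimal forms. It follows that $de^{\kappa\varsigma}/d\ell=\kappa Fe^{\kappa\varsigma}$ has a positive limit, and the distance to a self-similar line tends to $0$.

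The maps $(s,w,\sigma)\mapsto(s,\,w+X_1s,\,\sigma+X_2s+X_3w)$ preserve $F$, and any form can be made block diagonal by one of them. Since $V\to\infty$ and $W^{-1}\to0$, such a map moves $G^0(\ell)$ by $o(1)$. So every flow line is asymptotic to a self-similar one.

By Lemma \ref{convex}, the flow line passing through $G_n$ at time $n\vt$ stays within $C/n$ of all later terms of the sequence. Two self-similar lines remain at constant distance from each other. So the self-similar lines attached to the $G_n$ form a Cauchy sequence, and its limit is the required $G^0$.
\end{proof}

\subsection{One Change of Scale}
Consider any solution with $\B_1\subset U\cap U^*$. Put $\phi=u-|x|^2/2$, $\phi^*=v-|y|^2/2$, and
\[
\delta=\sup_{\B_1}(|\phi|+|\phi^*|),\qquad\tau=\mathrm{Lip}(f|_{\B_1})\,\mathrm{Lip}(k|_{\B_1}),\qquad\eps=\delta+\tau.
\]
In this subsection $\eps$ is small and the constants depend only on $d$. Fix a smooth radial $\eta\ge0$ of mass one supported in $\B_{1/2}$, and let $\eta_\rho=\rho^{-d}\eta(\cdot/\rho)$. Let $\Delta_P$ be the Laplacian along $\spn P$. The next lemma is in the spirit of the harmonic approximation of Goldman--Otto \cite{GO}.

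\begin{lem}\label{linear}
If $(x,y)\in\Gamma$ and $x$ or $y$ lies in $\B_{7/8}$, then $|x-y|\le C\sqrt\eps$. For $\chi\in C_c^\infty(\B_{3/4})$,
\begin{equation}\label{weak}
\int\phi\,\Delta\chi=\int fk\,\Delta_P\chi+O(\eps^2\|\chi\|_{C^2}).
\end{equation}
Let $\phi_0$ be the Newton potential with $\Delta\phi_0=\operatorname{div}(1_{\B_1}k\nabla f)$. There is a harmonic function $H$ such that, on $\B_{1/2}$ and with $\omega=1/(2d+6)$,
\[
\phi=\phi_0+H+O(\eps^{1+\omega}),\qquad\phi+\phi^*=fk+O(\eps^{1+\omega}).
\]
\end{lem}
\begin{proof}
By convexity, subgradients of $u$ at $x\in\B_{7/8}$ lie within $C\sqrt\delta$ of $x$. Lemma \ref{basic}(1) then gives the first claim. By Lemma \ref{basic}(2), $\phi$ and $\phi^*$ are subharmonic. So Caccioppoli's inequality gives $\|\nabla\phi\|_{L^2(\B_{7/8})}\le C\delta$, and
\[
Tx-x=\nabla\phi(x)-k(Tx)\nabla f(x)
\]
is $O(\eps)$ in $L^2(\B_{7/8})$. Taylor expansion in the identity $\int\chi\circ T=\int\chi$ now yields
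\[
\int\nabla\chi\cdot(\nabla\phi-k\nabla f)=O(\eps^2\|\chi\|_{C^2}).
\]
This is \eqref{weak}, because $k$ is constant along $\spn P$. Similarly, the identity $\phi(x)+\phi^*(Tx)=f(x)k(Tx)-\frac12|Tx-x|^2$ gives
\begin{equation}\label{weak2}
\int\chi\,(\phi+\phi^*-fk)=O(\eps^2\|\chi\|_{C^1}).
\end{equation}

Let $\chi$ run over translates of $\eta_\rho$ with $\rho=\eps^{1/(d+3)}$, so that both errors are $O(\eps\rho)$. We have $\phi\le\phi*\eta_\rho$, $\phi^*\le\phi^**\eta_\rho$ and $\phi+\phi^*\ge fk$. By \eqref{weak2}, all three are equalities up to $O(\eps\rho)$ on $\B_{1/2}$. By \eqref{weak}, the Laplacian of $(\phi-\phi_0)*\eta_\rho$ is $O(\eps\rho)$ there. Since $\|\phi_0\|_{C^{1/2}(\B_1)}\le C\tau$, the lemma follows.
\end{proof}

Let $M(\rho)$ be the trace-free part of $\int\phi\,D^2\eta_\rho$. For fixed $\theta\in(0,\frac18)$, a \emph{step} is the following operation. First move the origin to the point $(x_0,y_0)\in\spn Q\times Q^\perp$ with $y_0-x_0=\int\eta_\theta\nabla\phi$, taking $c_0=\int\eta_\theta\phi$. Then normalize at scale $\theta$ with $\cL=\exp(M(\theta)/2)$. Note that $x_0$, $y_0$ and $M(\theta)$ are $O(\delta)$. Primes denote quantities after the step, and $\vt=-\log\theta$.

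\begin{lem}\label{step}
For a suitable $\theta=\theta(d)$, we have $\delta'\le\delta/2+C\tau$ and $M'(1)=O(\delta^2)$. For any polytopes $K\subset\spn P$ and $K^*\subset\spn Q$,
\[
M(\theta)=M(1)-2\vt\nabla F_{K,K^*}(\Id)+O\Big(\eps^2+\sup_{\B_1}|fk-h_Kh_{K^*}|\Big).
\]
\end{lem}
\begin{proof}
Up to $O(\tau+\eps^{1+\omega})$, we have $\phi=H$ and $\phi^*=-H$. By the mean value property, the step removes the second order Taylor polynomial of $H$ from both, up to errors of the same size. So
\[
\delta'\le C\theta\delta+C_\theta(\tau+\eps^{1+\omega}),
\]
with $C$ independent of $\theta$. The first claim follows for small $\theta$.

Next, $\int\eta D^2u'=\cL^{-1}(\Id+\int\phi D^2\tilde\eta)\cL^{-1}$, where $\tilde\eta(x)=\eta_\theta(\cL(x-x_0))$ is within $O(\delta)$ of $\eta_\theta$ in $C^2$. The trace-free part of this matrix is $O(\delta^2)$.

Finally, let $\bar\eta=\int_\theta^1\eta_\rho\,d\rho/\rho$, which has mass $\vt$. Let $\zeta$ be the compactly supported radial function with $\nabla\zeta=x\bar\eta$. Then $\Delta\zeta=\eta_\theta-\eta$. Put $\Omega=h_{K^*}\Delta h_K$ and apply \eqref{weak} with $\chi=\partial_i\partial_j\zeta$. Up to the stated error,
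\[
\int\phi\,\partial_i\partial_j(\eta_\theta-\eta)=-\langle x_j\partial_i\Omega,\bar\eta\rangle.
\]
The distribution $x_j\partial_i\Omega$ is homogeneous of degree zero, so its average over rotations is constant. We may therefore replace $\bar\eta$ by $\vt$ times the Gaussian density, which gives $-\vt\,\E\partial_i\partial_j\Omega$. The two factors of $\Omega$ depend on independent variables. By \eqref{gauss},
\[
\E\Delta h_K=\tr M_K,\qquad\E\nabla\Delta h_K=0,\qquad\E D^2\Delta h_K=-M_K.
\]
Hence $\E D^2\Omega=2\nabla F_{K,K^*}(\Id)$.
\end{proof}

\section{Mixed Coordinates and the Asymptotics of the Metric}\label{secA}

We now iterate. After $n$ steps the solution has been translated, and normalized at scale $\theta^n$ by some form $G_n$. The point $G_{n+1}$ is the Riemannian exponential at $G_n$ of the current matrix $M(\theta)$.

Suppose that $f,k\ge0$ have the form
\[
f(x)=\max_p\big(p\cdot x-e^{-\ell_p}\diam P\big),\qquad k(y)=\max_q\big(q\cdot y-e^{-\ell_q}\diam Q\big),
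\]
where $p,q$ run over the vertices and $\ell_p,\ell_q\in(-\infty,\infty]$. Let $P(\ell)$ and $Q(\ell)$ be the hulls of the vertices with $\ell_p\ge\ell$ and $\ell_q\ge\ell$. They contain $0$, because $f,k\ge0$. Put $F_\ell=F_{P(\ell),Q(\ell)}$. Let $\bar G$ solve $d\bar G/d\ell=-2\nabla F_\ell(\bar G)$ for $\ell>0$, with $\bar G=\Id$ for $\ell\le0$.

\begin{prop}\label{track}
Suppose that $\delta+\diam P\diam Q\le C_1/L$, where the number $L$ is large in terms of $C_1$, $d$ and the number of vertices. Then the steps can be repeated indefinitely, and with $L_n=L+n\vt$,
\[
\eps_n\le C/L_n,\qquad\dist(G_n,\bar G(n\vt))\le C/L.
\]
If all $\ell_p,\ell_q$ are infinite, then also $\dist(G_{n+1},\Phi_\vt G_n)\le C/L_n^2$ for $n\ge1$. The constant $C$ depends on the same three data.
\end{prop}
\begin{proof}
Deleting a vertex decreases $F$. So by Lemma \ref{convex}, both $F_\ell(\bar G(\ell))$ and the speed of $\bar G$ are at most $C/(L+\ell)$ for $\ell>-L$. Assume inductively that $\dist(G_j,\bar G(j\vt))\le1$ for $j\le n$. Then
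\[
\|G_n^{\pm1/2}\|\le N_n:=C(L_n/L)^C,
\]
and we may take $N_n\ge e^\vt$.

In the $n$th coordinates, the affine piece of $f$ belonging to $p$ has slope at most $N_n\diam P$ and constant term $-e^{n\vt-\ell_p}\diam P$. If $\ell_p<\ell':=n\vt-\log N_n$, this piece is negative on $\B_1$ and can be discarded. Since $\log N_n\le L_n/2$, the distance from $G_n$ to $\bar G(\ell')$ is bounded. Therefore
\[
\tau_n\le CF_{\ell'}(G_n)\le C/L_n.
\]
The recursion $\delta_{j+1}\le\delta_j/2+C\tau_j$ then gives $\eps_n\le C/L_n$, so the next step is defined.

Let $\beta_n$ be the distance from $G_{n+1}$ to the result of flowing $G_n$ from time $n\vt$ to time $(n+1)\vt$. We always have $\beta_n\le C/L_n$. Let $d_n$ be the distance from $n\vt$ to the nearest deletion time, and suppose that $n\ge1$ and $e^{d_n}>N_n$. Then no vertex is deleted during the step. On $\B_1$, the function $fk$ differs by at most $CN_ne^{-d_n}/L$ from the product of the support functions of the normalized $P(n\vt)$ and $Q(n\vt)$. The previous step left $M(1)=O(L_n^{-2})$. Lemmas \ref{step} and \ref{convex} thus give
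\[
\beta_n\le CL_n^{-2}+CN_ne^{-d_n}/L.
\]
If $e^{d_n}\le N_n$, this follows from the first bound. A weighted geometric mean of $L/L_n$ and $N_ne^{-d_n}$ cancels the powers of $L_n/L$, so
\[
\beta_n\le CL_n^{-2}+Ce^{-d_n/C}/L\qquad(n\ge1).
\]
The sum of the $\beta_n$ is therefore at most $C/L$. Since the flow does not increase distances, $\dist(G_{n+1},\bar G((n+1)\vt))\le C/L$. This closes the induction.
\end{proof}

\begin{cor}\label{point}
The successive origins converge to a point $(x_\infty,y_\infty)\in\Gamma$, which is $O(1/L_n)$ in the $n$th coordinates. It is the only point of $\Gamma$ with $x=x_\infty$, the only one with $y=y_\infty$, and the only one with $z=0$. If the flow stops and $u$ is smooth near $x_\infty$, then
\[
\dist(D^2u(x_\infty),\bar G(\infty))\le C/L.
\]
\end{cor}
\begin{proof}
The $n$th step moves the origin by $O(1/L_n)$ and shrinks the unit ball by a definite factor. This gives convergence. The limit lies in $\Gamma$, since $u+v-c=O(\theta^{2n})$ at the $n$th origin. If $(x_\infty,y)\in\Gamma$, then by Lemma \ref{linear} the point $y$ lies in all the successive unit balls, so $y=y_\infty$. The same holds with $x$ and $y$ exchanged. The steps preserve $z$, so Lemma \ref{basic}(3) gives the third uniqueness claim.

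If the flow stops, the $G_n$ are bounded. Then $\delta_n\to0$ and Taylor's formula force $G_n\to D^2u(x_\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{The singular point.} By Proposition \ref{flat}, we can apply Proposition \ref{track}, with no deletions, to $u_r,v_r$ for one small $r$. In the original coordinates this gives scales $e^{-\ell_n}$, with $\ell_n=n\vt-\log r$, and forms $G_n$ such that
\begin{equation}\label{pseudo}
\dist(G_{n+1},\Phi_\vt G_n)=O(n^{-2}),\qquad F_{P,Q}(G_n)=O(1/n).
\end{equation}
Lemma \ref{limit} provides a self-similar $G^0$ with $\dist(G_n,G^0(\ell_n))\to0$. This defines $V_0$, $E$ and $W_0$.

The point in Corollary \ref{point} is $(0,0)$, so undoing the translations costs only $O(1/n)$. Consecutive forms $G_n$ are $O(1/n)$ apart. Hence, after normalizing by $G_n$ at scale $e^{-\ell_n}$, we have $\phi,\phi^*=O(1/n)$ on $\B_2$ and
\begin{equation}\label{growth}
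|\phi(x)|+|\phi^*(x)|\le\frac Cn|x|^2\big(1+|\log|x||\big),\qquad\frac1n\le|x|\le n.
\end{equation}

\emph{Nearby points.} Given a small $z$, choose $n$ with $\ell_n=L/2+O(1)$. Choose vertices in $\partial h_P(s)$ and $\partial h_Q(t)$ and apply \eqref{gauge}. Move the origin to $((s,w,0),(0,0,t))$, and normalize by $G_n$ at scale $e^{-\ell_n}$. In these coordinates the shears move points of $\B_2$ by $O(1/L)$. The translation is exponentially small in $L$, because $\|G_n^{\pm1}\|\le L^C$. So Proposition \ref{track} applies again, with uniform constants. If we start its clock at $\ell_n$, the vertex $p$ is deleted at time
\begin{equation}\label{times}
-\log(h_P(s)-p\cdot s)+\log\diam(G_n^{-1/2}P),
\end{equation}
and similarly for $Q$, with $G_n^{1/2}Q$.

By Corollary \ref{point}, each small $z$ is attained at exactly one point of $\Gamma$, and no other point of $\Gamma$ has the same $x$ or $y$. Since $\Gamma$ is compact, $z$ is a local homeomorphism at $(0,0)$. By invariance of domain, so are $x$ and $y$. Smoothness off $\Sigma$ now follows from Section \ref{setup}.

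Let $z\notin\Sigma$. By Corollary \ref{point}, the Hessian $G$ in \eqref{mixed} is within $O(1/L)$ of the endpoint of the flow that starts at $G_n$ and has deletion times \eqref{times}. Changing each deletion time by at most $\alpha\le L/4$ moves the endpoint by $O(\alpha/L)$. Indeed, the two flows have speed $O(1/L)$, and they obey the same equation outside a set of times of length $O(\alpha)$. We may therefore drop the second term of \eqref{times}, which is $O(\log L)$, and replace $G_n$ by $G^0(\ell_n)$, at a total cost of $o(1)$. The endpoint becomes $V_z\oplus E\oplus W_z^{-1}$, and \eqref{mixed} gives the first formula.

If $\dist(z,\Sigma)\ge|z|^{1+o(1)}$, no vertex is deleted before time $L-O(1)$, and the flow stops by time $(1+o(1))L$. This gives the second formula.

\emph{Existence.} A unimodular diagonal map makes $\diam P\diam Q$ as small as we like. Take an optimal plan and Kantorovich potentials for $U=U^*=\B_2$. By Lemma \ref{basic}(1), the plan is a graph over each factor, so we have a solution. As $\diam P\diam Q\to0$, the potentials converge on $\B_2$, up to constants, to those of the identity map. So Proposition \ref{track} applies. Moving the origin to the point given by Corollary \ref{point} produces a centered solution.
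\end{proof}

\section{Symmetries of the Simplex and the Second Order Term}\label{secB}

Consider the solution attached to the simplex in Section \ref{reduction}. The John ellipsoid and the steps are equivariant, so the forms $G_n$ in \eqref{pseudo} are invariant under the permutations of $I$ and $J$. Hence
\[
G_n=\lambda_n|s|^2+E_n(w)+\mu_n^{-1}|\sigma|^2,
\]
where $|\sigma|$ is the norm dual to $|t|$.

The flow from such a form can be integrated. Let $I(\ell)$ and $J(\ell)$ index the vertices that remain at time $\ell$, and let $a'+1$ and $b'+1$ be their sizes. Let $|ds|^2_{I(\ell)}$ be the sum of the squared deviations of the $ds_i$, $i\in I(\ell)$, from their mean. Since the sets $I(\ell)$ and $J(\ell)$ are nested, \eqref{flow} is solved by $dV=|ds|^2_{I(\ell)}d\lambda$ and $dW=|dt|^2_{J(\ell)}d\mu$, where
\[
\frac{d\lambda}{d\ell}=\frac{\gamma_{a'}\gamma_{b'}}{a'}\sqrt{\frac\lambda\mu},\qquad\frac{d\mu}{d\ell}=\frac{\gamma_{a'}\gamma_{b'}}{b'}\sqrt{\frac\mu\lambda}
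\]
until $a'b'=0$, after which $\lambda$ and $\mu$ are constant. Between deletions, $\lambda^{a'}/\mu^{b'}$ is constant and $\sqrt{\lambda\mu}$ is affine with slope $\frac12(\frac1{a'}+\frac1{b'})\gamma_{a'}\gamma_{b'}$. Thus
\begin{equation}\label{explicit}
V_z(ds)=\int_0^\infty|ds|_{I(\ell)}^2\,d\lambda(\ell),\qquad W_z(dt)=\int_0^\infty|dt|^2_{J(\ell)}\,d\mu(\ell),
\end{equation}
and both integrals are finite sums. With $\gamma=\gamma_a\gamma_b$, the initial segment is
\[
\lambda=C_0(\kappa\gamma\ell)^{\frac{2b}{a+b}},\qquad\mu=C_0^{-1}(\kappa\gamma\ell)^{\frac{2a}{a+b}}.
\]

By \eqref{pseudo}, $E_n$ and $\lambda_n^a/\mu_n^b$ converge at the rate $O(1/n)$. It remains to determine $\sqrt{\lambda_n\mu_n}$.

\begin{prop}\label{second}
We have $\sqrt{\lambda_n\mu_n}=\kappa\gamma(\ell_n+\nu\log\ell_n)+O(1)$.
\end{prop}
\begin{proof}
\emph{Step 1: two identities.} Define
\[
\Lambda(\ell)^2=\frac{a\int|\sigma|^2\exp(-e^{2\ell}u)\,dx}{b\int|s|^2\exp(-e^{2\ell}u)\,dx}.
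\]
In normalized coordinates, convexity makes the contribution of $|x|>\frac12\log^2\ell$ to all integrals in this proof $O(\ell^{-10})$. (For integrals containing a gradient, use the coarea formula and the convexity of the sections.) We omit such errors. By \eqref{growth}, $\Lambda(\ell)=\sqrt{\lambda_n\mu_n}+O(1)$ whenever $\ell=\ell_n+O(1)$.

Fix $\ell$. Normalize at scale $e^{-\ell}$ by an invariant form within $O(1/\ell)$ of $G_n$ for which $\sqrt{\lambda\mu}=\Lambda(\ell)$. The cost becomes $x\cdot y+\eps f(x)k(y)$, where now
\[
\eps=1/\Lambda(\ell)\asymp1/\ell,\qquad f=\max s_i,\qquad k=\max t_j.
\]
Divide Lebesgue measure by $(2\pi)^{d/2}$, and put
\[
\cA x=(s/a,\,0,\,-\sigma/b),\qquad Y=\cA x\cdot x,\qquad\Xi=2u-x\cdot\nabla u=u-v\circ T.
\]
Our normalization says that $\int Ye^{-u}=0$. Integration by parts then gives $\int Y\,x\cdot\nabla u\,e^{-u}=0$. Differentiating the definition of $\Lambda$, we find
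\begin{equation}\label{id1}
\frac{d\log\Lambda}{d\ell}=\frac1{2\mathcal I}\int\Xi Ye^{-u},\qquad\mathcal I=\frac1a\int|s|^2e^{-u}.
\end{equation}
Since $\tr\cA=0$, the integrals of $\cA x\cdot\nabla u\,e^{-u}$ and $\cA y\cdot\nabla v\,e^{-v}$ vanish. On the graph of $T$ we have $\cA x\cdot\nabla u-\cA y\cdot\nabla v=2\kappa\eps f(x)k(y)$. Therefore
\begin{equation}\label{id2}
\int(e^\Xi-1)(Y+\cA x\cdot\nabla\phi)\,e^{-u}=2\kappa\eps\int f\,(k\circ T)\,e^{\Xi-u}.
\end{equation}
This identity determines \eqref{id1} to second order from a first order expansion of $\phi$.

\emph{Step 2: the first order expansion.} We construct a continuous function $\phi_1$ of polynomial growth with
\begin{equation}\label{phi1}
\Delta\phi_1=k\Delta f,\qquad2\phi_1-x\cdot\nabla\phi_1=\tfrac\gamma2Y.
\end{equation}
Start with the Newton potential solving the first equation on $\B_1$. Since $k\Delta f$ is homogeneous of degree zero, $2\phi_1-x\cdot\nabla\phi_1$ is harmonic there. Expand it in homogeneous harmonic polynomials. By subtracting a harmonic function from $\phi_1$ we can remove all terms except a quadratic form $Y_1$. Then extend $\phi_1$ to $\R^d$ by
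\[
\phi_1(\rho x)=\rho^2\big(\phi_1(x)-Y_1(x)\log\rho\big).
\]
The operator $\mathcal N=x\cdot\nabla-\Delta$ multiplies the Hermite components $f_i$ and $k_j$ by $i$ and $j$, and
\[
(\mathcal N-2)\phi_1=k\,(\mathcal N-1)f-Y_1 .
\]
By symmetry and \eqref{gauss}, $f_1=0$ and $f_2=\frac{\gamma_a}{2a}(|s|^2-a)$, and similarly for $k$. In degree two we get $Y_1=f_2k_0-f_0k_2=\frac\gamma2Y$, which proves \eqref{phi1}. The other degrees give
\begin{equation}\label{hermite}
\phi_1=\sum_{i+j\ne2}\frac{i-1}{i+j-2}\,f_ik_j+(\text{a Hermite polynomial of degree two}).
\end{equation}
We are free to add a harmonic quadratic form to $\phi_1$.

Let $\rho=\ell^{\omega/4}$. By \eqref{growth}, Lemma \ref{linear} applies on $\B_\rho$ after a dilation. It shows that on $\B_{\rho/2}$ the function $\phi-\eps\phi_1$ is within $C\rho^2(\eps\log\ell)^{1+\omega}$ of a harmonic function of size $C\eps\rho^2\log\ell$. From now on we work on balls of radius comparable to $\log^2\ell$, and decrease $\omega>0$ as needed to absorb powers of $\log\ell$.

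On such a ball the harmonic function equals its second order Taylor polynomial up to $O(\eps^{1+\omega})$. Evaluating on $|x|=\eps^{\omega/2}$ and using \eqref{growth} shows that the constant and linear terms are also $O(\eps^{1+\omega})$, for a smaller $\omega$. We absorb the quadratic term into $\phi_1$ and obtain
\[
\phi=\eps\phi_1+O(\eps^{1+\omega}).
\]
Since $\int Ye^{-u}=0$, we have $\E[Y\phi_1]=O(\eps^\omega)$. So we may arrange that $\E[Y\phi_1]=0$, that is,
\[
\beta:=\tfrac1a\E\Delta_s\phi_1=\tfrac1b\E\Delta_\sigma\phi_1.
\]

Both $\phi$ and $\eps\phi_1$ are subharmonic, so their Laplacians have mass $O(\eps)$ up to logarithms. Integration by parts gives $\nabla\phi=\eps\nabla\phi_1+O(\eps^{1+\omega})$ in $L^2$. Hence $\Xi=\frac12\eps\gamma Y+O(\eps^{1+\omega})$ in $L^2$. By convexity, $\nabla\phi$, $\Xi$ and $Tx-x$ are uniformly $O(\eps^{1/3})$. Finally,
\[
k\circ T=k+\eps\nabla k\cdot\nabla\phi_1+O(\eps^{1+\omega})\quad\text{in }L^1.
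\]
To see this, note that $\nabla k\cdot(Tx-x)=\nabla k\cdot\nabla\phi$. The remainder in the linear approximation of $k$ is $O(|Tx-x|)$, and it vanishes outside a $C\eps^{1/3}$-neighborhood of finitely many hyperplanes. The Cauchy--Schwarz inequality bounds it.

\emph{Step 3: Gaussian integrals.} Substituting in \eqref{id2} gives, up to $O(\eps^{2+\omega})$,
\begin{multline*}
\int\Xi Ye^{-u}=2\kappa\gamma\eps+2\kappa\eps^2\,\E\big[f\nabla k\cdot\nabla\phi_1-fk\phi_1+\tfrac\gamma2Yfk\big]\\
-\eps^2\,\E\big[\tfrac\gamma2Y\cA x\cdot\nabla\phi_1+\tfrac{\gamma^2}8Y^3\big].
\end{multline*}
Let $\mathcal S$ be the sum in \eqref{nu}. Gaussian integration by parts, \eqref{gauss} and \eqref{hermite} give
\begin{gather*}
\E\phi_1=\tfrac\gamma2,\qquad\E[Yfk]=\gamma\big(\tfrac1a-\tfrac1b\big),\qquad\E Y^3=8\tr\cA^3=16\kappa\big(\tfrac1a-\tfrac1b\big),\\
\E[f\nabla k\cdot\nabla\phi_1-fk\phi_1]=\E[\phi_1f(\mathcal N-1)k]=\mathcal S-\tfrac{\gamma^2}2.
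\end{gather*}
In the last line, degree two contributes $-\frac\gamma2\E[Y\phi_1]=0$. In the same way,
\begin{align*}
\E[Y\cA x\cdot\nabla\phi_1]&=\E\big[\big(\tfrac1a\Delta_s-\tfrac1b\Delta_\sigma\big)^2\phi_1\big]+2\,\E\big[\big(\tfrac1{a^2}\Delta_s+\tfrac1{b^2}\Delta_\sigma\big)\phi_1\big]\\
&=\gamma\big(-\tfrac3{2a^2}-\tfrac1{ab}+\tfrac1{2b^2}\big)+4\kappa\beta
=-\kappa\gamma\big(\tfrac3a-\tfrac1b\big)+4\kappa\beta.
\end{align*}
Adding these terms, we obtain
\begin{align*}
\int\Xi Ye^{-u}&=2\kappa\Big(\gamma\eps+\big(\mathcal S+\tfrac{\kappa\gamma^2}2-\tfrac{\gamma^2}2-\gamma\beta\big)\eps^2\Big)+O(\eps^{2+\omega}),\\
\mathcal I&=1-\big(\tfrac\gamma2+\beta\big)\eps+O(\eps^{1+\omega}).
\end{align*}
The unknown $\beta$ cancels in \eqref{id1}, which becomes
\[
\frac{d\Lambda}{d\ell}=\kappa\gamma+\frac{\kappa^2\gamma^2\nu}\Lambda+O(\ell^{-1-\omega}).
\]
Integrating once gives $\Lambda=\kappa\gamma\ell+O(\log\ell)$. Substituting this and integrating again proves the proposition.
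\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We repeat the comparison of flows in the proof of Theorem \ref{A}, with $\ell_n=L/2+O(1)$. By Proposition \ref{second},
\[
\dist\big(G_n,G^0(\ell_n+\nu\log L)\big)=O(1/L).
\]
The second term of \eqref{times} is $-\frac b{a+b}\log L+O(1)$ for $P$, and $-\frac a{a+b}\log L+O(1)$ for $Q$. After we advance the clock by $\nu\log L$, the deletion times are therefore those of $z'$, up to $O(1)$. This discrepancy moves the endpoint by $O(1/L)$, and the first formula follows from \eqref{mixed}.

In the region of the second formula, the first deletion and the end of the flow both occur at time $L+(\nu-\frac{\max(a,b)}{a+b})\log L+O(1)$. Evaluating \eqref{selfsim} at this time completes the proof.
\end{proof}

\end{document}
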